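\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,esint,a4wide}
\usepackage[breaklinks=true,bookmarks=false]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\tb}{t_{\mathbf b}}
\newcommand{\xb}{x_{\mathbf b}}
\newcommand{\tf}{t_{\mathbf f}}
\newcommand{\xf}{x_{\mathbf f}}
\newcommand{\Qg}{Q_{\mathrm{gain}}}
\newcommand{\cP}{\mathcal P}
\newcommand{\cM}{\mathcal M}
\newcommand{\cT}{\mathcal T}
\newcommand{\st}{\mathsf t}
\newcommand{\sx}{\mathsf s}
\newcommand{\jv}{\langle v\rangle}
\DeclareMathOperator*{\esssup}{ess\,sup}

\begin{document}
\title[Blow-up with non-isothermal boundary]{Finite-time Blow-up for the hard sphere Boltzmann equation with Non-isothermal boundary}
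\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the three-dimensional hard sphere Boltzmann equation with diffuse reflection can blow up in finite time. The domain is bounded, strictly convex, and smooth except at two conical points. The wall temperature is independent of time, smooth away from these points, and uniformly as close to a constant as we wish. For a large class of initial data, which includes constant Maxwellians, the density becomes unbounded.
\end{abstract}

\maketitle

\section{Introduction}
A basic question about the Boltzmann equation
\begin{equation}\label{F}
\p_tF+v\cdot\nabla_xF=Q(F,F)\quad\text{in }\ \R_+\times\Omega\times\R^3
\end{equation}
is whether a solution which starts out bounded remains bounded. We study it for hard spheres, that is, $Q(F_1,F_2)=\Qg(F_1,F_2)-\nu(F_1)F_2$ with
\[
\Qg(F_1,F_2)=\int_{\R^3}\!\int_{\mathbb S^2}|(v-u)\cdot\omega|F_1(u')F_2(v')\dd\omega\dd u,\qquad \nu(F)=2\pi\int_{\R^3}|v-u|F(u)\dd u,
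\]
where $v'=v-[(v-u)\cdot\omega]\omega$ and $u'=u+v-v'$. The gas is reflected diffusely by a wall with outward normal $n$ and temperature $T_W$:
\begin{equation}\label{bc}
F(t,y,v)|_{n\cdot v<0}=M_W(y,v)\,z(t,y),\qquad z(t,y):=\int_{n\cdot u>0}F(t,y,u)\,(n\cdot u)\dd u .
\end{equation}
Here $M_W(y,v)=M_{T_W(y)}(v)$ and $M_T(v)=\frac1{2\pi T^2}e^{-|v|^2/2T}$. We call $z$ the \emph{wall flux}.

The convergence theorem of Desvillettes--Villani \cite{DV} assumes that the solution and its derivatives are bounded uniformly in time. Under \eqref{bc}, bounds of this kind come from perturbation theory. Bounded solutions near equilibrium were constructed in \cite{Guo,DW} for isothermal walls, and by Esposito--Guo--Kim--Marra \cite{EGKM} when $\|T_W-1\|_\infty$ is small. First derivatives were controlled in convex domains in \cite{GKTT,CK1}, and Chen--Kim \cite{CK2} proved their exponential decay in $L^p$, $p<3$. It is natural to ask whether such bounds survive for large data.

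Singularities have recently been built from implosions of the compressible Euler equations: for the Landau equation in \cite{BCG}, and for the Boltzmann equation in \cite{JSWZZ,CGJSY}. These results concern the kernels $|v-u|^\gamma$ with $\sqrt3<\gamma\le2$. Hard spheres correspond to $\gamma=1$, where the known smooth isentropic implosions cannot be lifted to the kinetic level \cite{GHS}. The hard sphere non-uniqueness announced in \cite{OA} is set in the class of finite entropy solutions. To our knowledge, no finite-time blow-up of a bounded solution of the three-dimensional hard sphere equation has appeared in the literature.

We obtain one by a different mechanism, which uses the non-isothermal wall.

\begin{theorem}[Informal statement of the Main Theorem]\label{thm:informal}
For every $\delta>0$ there are a bounded strictly convex domain $\Omega\subset\R^3$, smooth except at two conical points, and a time-independent wall temperature, smooth away from these points and satisfying $|T_W-1|\le\delta$, with the following property. For some constant Maxwellian initial datum, and for all nearby nonnegative data, the solution of \eqref{F}--\eqref{bc} exists only up to a finite time $t_*$, and
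\[
\sup_{t<t_*}\Big\|\int_{\R^3}F(t,\cdot,v)\dd v\Big\|_{L^\infty(\Omega)}=\infty .
\]
\end{theorem}

The theorem has two consequences. First, convexity of the domain and closeness of $T_W$ to a constant do not guarantee even the zeroth order bound required in \cite{DV}. Second, among \emph{smooth} strictly convex domains with smooth $T_W$, which is the setting of \cite{CK2}, there is no large data estimate in terms of the size of the domain, of $\|T_W-1\|_\infty$ and of the data (Corollary \ref{cor}).

\textbf{Notations.} We set $\jv=\sqrt{1+|v|^2}$ and
\[
m_i(v)=\jv^{-i}e^{-|v|^2/4},\qquad m=m_5,\qquad \|F\|=\sup_{x,v}|F(x,v)|/m(v).
\]
We write $X\lesssim Y$ for $X\le CY$. Constants never depend on the aperture $\theta$ introduced below. The symbol $\fint$ denotes an average, taken over one period for periodic functions.

\section{Results}

\subsection{Basic setting}
Write $x=(s,x_\perp)$ and $v=(v_1,v_\perp)$ with $x_\perp,v_\perp\in\R^2$. Let
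\[
q(x_\perp)=\tfrac14x_2^2+x_3^2,\qquad E=\{q<1\}\subset\R^2,\qquad h(s)=s(1-s).
\]
For $0<\theta\ll1$ our domain is the spindle
\begin{equation}\label{domain}
\Omega=\{0<s<1,\ \xi(x)<0\},\qquad \xi(x)=q(x_\perp)-\theta^2h(s)^2 .
\end{equation}
It is strictly convex, because $\sqrt q$ is a Euclidean norm and $h''<0$. Its tips are $p_0=(0,0)$ and $p_1=(1,0)$. The rest of the boundary, denoted by $\Gamma$, is smooth.

Let $0<\e\le\frac14$, $k>0$, and $\eta\in C^\infty(\p E)$ with $|\eta|\le1$. For $|b|\le1$ define a periodic pattern on the cylinder $\R\times\p E$ by
\[
\cT_b(\sigma,Y)=1+\e\big[\cos k\sigma+b\,\eta(Y)\sin k\sigma\big].
\]
Fix a smooth $b_\infty:(0,\infty)\to[-1,1]$ such that
\[
b_\infty(2s)=b_\infty(s),\qquad b_\infty=1\ \text{on }[1,1.9]\text{ and near }2,\qquad b_\infty=-1\ \text{on }[1.93,1.96].
\]
Put $b=b_\infty$ on $(0,\frac12]$ and $b=1$ on $[\frac12,1)$. The wall temperature is
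\begin{equation}\label{TW}
T_W(y)=\cT_{b(s)}\Big(\frac{\phi(s)}\theta,\frac{y_\perp}{\theta h(s)}\Big),\qquad \phi(s)=\log\frac s{1-s}.
\end{equation}
Thus $T_W\in C^\infty(\Gamma)$ and $|T_W-1|\le2\e$. Since $h\phi'=1$, the local period of $T_W$ is comparable to the local width $\theta h$.

Let $\tb(x,v)=\sup\{\tau\ge0:x-\tau v\in\bar\Omega\}$ and $\xb=x-\tb v$. Let $\tf(x,v)=\tb(x,-v)$ and $\xf=x+\tf v$.

\begin{definition}
A \emph{solution} on $[0,t_1]$ with Borel datum $F_0\ge0$ is a Borel function $F\ge0$ with $\sup_{t\le t_1}\|F(t)\|<\infty$ such that $F=f+g$ everywhere, where
\[
f=\begin{cases}F_0(x-tv,v),&t<\tb,\\ z(t-\tb,\xb)M_W(\xb,v),&t\ge\tb,\end{cases}\qquad g=\int_0^{\min\{t,\tb\}}Q(F,F)(t-\tau,x-\tau v,v)\dd\tau .
\]
If $t\ge\tb$ and $\xb$ is a tip, we set $f=0$.
\end{definition}

By Lemma \ref{lem:local}, every datum with $\|F_0\|<\infty$ has a unique solution on a maximal interval $[0,t_*)$.

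\subsection{Main result}

\begin{theorem}\label{thm:main}
There exist $k$, $\eta$, $\e_0>0$ and $C_*$ with the following property. For every $0<\e\le\e_0$ and $A\ge1$ there are $\theta_0>0$ and $C_A$ such that, if $0<\theta\le\theta_0$ in \eqref{domain} and \eqref{TW}, and
\begin{equation}\label{data}
0\le F_0\le A\,m,\qquad \bar\rho:=\frac1{|\Omega|}\iint_{\Omega\times\R^3}F_0\dd x\dd v\ \ge\ C_*\e^{-2},
\end{equation}
then $t_*\le C_*/\theta$ and
\begin{equation}\label{blowup}
\sup_{t<t_*}\Big\|\int_{|v|\le1}F(t,\cdot,v)\dd v\Big\|_{L^\infty(\Omega)}=\infty .
\end{equation}
The singularity is confined to the tips:
\begin{equation}\label{tipbound}
\int_{\R^3}\jv^2F(t,x,v)\dd v\le\frac{C_A}{s(1-s)}\qquad\text{for }t<t_* .
\end{equation}
\end{theorem}

\begin{remark}
For $A$ large, \eqref{data} admits constant Maxwellians and their neighborhoods, which gives Theorem \ref{thm:informal}. It also admits data in $C_c^\infty(\Omega\times\R^3)$, which are compatible with \eqref{bc} to all orders. No symmetry is assumed. By \eqref{blowup}, both the density and the $L^\infty_{x,v}$ norm of $F$ blow up. In \cite{JSWZZ,CGJSY} the latter stays bounded.
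\end{remark}

\begin{remark}
The singularity is a nonlinear effect. Without collisions, the same domain, temperature and data give a solution with $\|F(t)\|\lesssim A$ for all time (Lemma \ref{lem:local}). There is no conflict with \cite{EGKM}, where the admissible $\|T_W-1\|_\infty$ depends on the domain and on the mass.
\end{remark}

\begin{remark}
Our proof needs the conical point, and it needs $T_W$ to oscillate at all scales near that point, so $T_W$ is discontinuous at the tips. In this respect the result is analogous to the blow-up of Elgindi--Jeong \cite{EJ} for the Euler equations in a domain with a corner. We do not settle the problem on the torus, or in a smooth domain with smooth $T_W$. There we obtain only the following statement.
\end{remark}

\begin{corollary}\label{cor}
Let $\Omega$, $T_W$, $F_0$, $t_*$ be as in Theorem \ref{thm:main}. Let $\Omega^j\subset\Omega$ be smooth strictly convex domains, with smooth wall temperatures in $[1-2\e,1+2\e]$, which agree with $\Omega$ and $T_W$ on $\{1/j\le s\le1-1/j\}$. Let $F^j$ be the solution in $\Omega^j$ with datum $F_0$, and $t_*^j$ its lifespan. Then
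\[
\sup\{\|F^j(t)\|:\ t<\min(t_*,t_*^j)\}\to\infty\qquad\text{as }j\to\infty .
\]
\end{corollary}

The wall acts as a Knudsen pump with infinitely many stages. A collisionless gas is not set in motion by an uneven temperature on a diffuse wall \cite{So}. The first collisional correction, however, carries an axial mass flux proportional to $z^2$, and we show that its coefficient is not zero. As $\theta\to0$, at every scale near the tip and on the time scale $1/\theta$, a multiple $Z$ of the wall flux then solves
\begin{equation}\label{limit}
\p_t(\lambda h^2Z)=\p_s\big(h^3(\p_sZ+c\,Z^2)\big).
\end{equation}
Here $\lambda>0$, and $c=\pm1$ where $b=\pm1$. The bounded steady states $1/Z=a+\int_0^sc$, $a>0$, have bounded mass, so a large mass has to concentrate at $s=0$.

The difficulty is that \eqref{limit} describes the gas only while $\theta hz\ll1$, and this could fail before any singularity forms. This is why the pump is \emph{reversed} on a short window in each dyadic interval. Since the drift is quadratic, a reversed window bounds the mass flux through it, however dense the gas is outside. This gives the scale-invariant bound $hz\le U$ for as long as the solution exists. But \eqref{limit} has no solution with large mass that obeys this bound for a long time.

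Several ingredients have precedents. Knudsen diffusion in a thin tube was justified by Babovsky \cite{Ba}. Formal diffusion models for Knudsen pumps are in \cite{ADTY}, and pumping by periodic walls is studied in \cite{Do}. Equation \eqref{limit} resembles the bosonic Fokker--Planck and Kompaneets equations, whose condensation is studied in \cite{To,LLP,CHR}; comparison arguments based on the cumulative mass appear in \cite{CHR}. Our H\"older estimate uses the rescaling method of \cite{AL,Si} and the Choquet--Deny argument \cite{CD}.

\textbf{Outline.} Section \ref{sec:prelim} contains the local theory, pointwise bounds and the pump coefficient. Section \ref{sec:holder} proves a H\"older estimate for $z$ and derives \eqref{limit}. Section \ref{sec:pde} studies \eqref{limit}. Theorem \ref{thm:main} is proved in Section \ref{sec:proof}, and Corollary \ref{cor} in the Appendix.

\section{Preliminary}\label{sec:prelim}

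\subsection{The gain term}

\begin{lemma}\label{lem:gain}
For a unit vector $e$ let $W_e(v)=1+|v\wedge e|^{-1}$. For $i=4,5$, uniformly in $e$ and $e'$,
\[
\Qg(m_iW_{e'},m_iW_{e})\lesssim m_i .
\]
\end{lemma}

\begin{proof}
Carleman's representation is
\[
\Qg(F_1,F_2)(v)=2\int_{\R^3}\frac{F_2(v+a)}{|a|}\int_{a^\perp}F_1(v+a')\dd a'\dd a .
\]
The measure is symmetric in $(a,a')$, and $|v+a|^2+|v+a'|^2=|v|^2+|v+a+a'|^2$. By symmetry we may restrict to $|v+a'|\ge|v|/\sqrt2$. This part is bounded by
\[
Cm_i(v)\int\frac{W_e(v+a)}{\langle v+a\rangle^{4}|a|}\int_{a^\perp}e^{-|v+a+a'|^2/4}\,W_{e'}(v+a')\dd a'\dd a .
\]
Let $\kappa=|a\cdot e'|/|a|>0$. In suitable Cartesian coordinates $(r_1,r_2)$ on the plane $v+a^\perp$,
\[
|(v+a')\wedge e'|=(r_1^2+\kappa^2r_2^2)^{1/2}\ge|r_1|^{3/4}|\kappa r_2|^{1/4}.
\]
Hence the inner integral is at most $C\kappa^{-1/4}$. As functions of $a$, $W_e(v+a)$ is bounded in $L^{7/4}$ on unit balls, and $\kappa^{-1/4}/|a|$ is bounded in $L^{7/3}$ on unit balls. H\"older's inequality on unit balls and the summability of $\langle v+a\rangle^{-4}$ finish the proof.
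\end{proof}

\subsection{The wall equation and local solvability}
For $\zeta$ defined on $\R\times\Gamma$ let
\begin{equation}\label{P}
\begin{split}
\cP\zeta(t,y)&=\int_{n\cdot v>0}\zeta(t-\tb,\xb)M_W(\xb,v)\,(n\cdot v)\dd v\\
&=\int_0^\infty\!\!\int_\Gamma\zeta(t-\tau,y')\frac{|n(y)\cdot(y-y')|\,|n(y')\cdot(y-y')|}{\tau^5}M_W\Big(y',\frac{y-y'}\tau\Big)\dd S_{y'}\dd\tau .
\end{split}
\end{equation}
Its adjoint with respect to $\mathrm dS\dd t$ is
\[
\cP^*\varphi(t,y)=\int_{n\cdot v<0}\varphi(t+\tf,\xf)M_W(y,v)|n\cdot v|\dd v .
\]
Since $\int_0^\infty M_T(r)r^3\dd r=1/\pi$ for every $T$, we have $\cP1=\cP^*1=1$.

Given a solution, put
\[
G_0=\int_{n\cdot v>0,\ \tb>t}F_0(y-tv,v)(n\cdot v)\dd v,\qquad G_1=\int_{n\cdot v>0}g\,(n\cdot v)\dd v,
\]
and extend $z,g,G_0,G_1$ by zero to $t<0$. Then
\begin{equation}\label{wall}
z-\cP z=G_0+G_1 .
\end{equation}
The function $g$ solves $\p_tg+v\cdot\nabla_xg=Q(F,F)$ with zero initial and incoming data, and $\int Q(F,F)\dd v=0$. So for smooth $\varphi(t,s)$ vanishing near the final time, Green's formula gives
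\begin{equation}\label{div}
\iint G_1\varphi\dd S\dd t=\iiint g\,(\p_t+v_1\p_s)\varphi\dd x\dd v\dd t .
\end{equation}

\begin{lemma}\label{lem:local}
Let $\Omega$ be bounded, strictly convex, and smooth except at finitely many points, and let $\frac12\le T_W\le\frac32$.

\textup{(a)} Let $\nu\ge0$, $|F_0|\le Am_i$ and $|S|\le Bm_i$, with $i=4$ or $5$. The problem $(\p_t+v\cdot\nabla_x+\nu)F=S$ with \eqref{bc} has a unique bounded mild solution. It is nonnegative if $F_0,S\ge0$. For an absolute constant $C_0$,
\[
|z|\le C_0(A+Bt),\qquad |F|\le C_0(A+Bt)m_i .
\]

\textup{(b)} If $0\le F_0\le Am$, then \eqref{F}--\eqref{bc} has a unique solution on $[0,1/(CA)]$, and it conserves mass. If $t_*<\infty$, then $\|F(t)\|\to\infty$ as $t\to t_*$.
\end{lemma}

\begin{proof}
(a) The flux solves $z=\cP_\nu z+G$, where $0\le\cP_\nu\le\cP$ and $G$ is the flux of particles which have not yet met the wall. For $t\ge0$ let
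\[
\kappa(t,y)=\int_{n\cdot v>0,\ \tb>t}M_W(\xb,v)(n\cdot v)\dd v .
\]
In each direction, $\tb>t$ is an upper bound on $|v|$. Moreover $\int_0^rm_i(r')r'^3\dd r'\lesssim\int_0^rM_T(r')r'^3\dd r'$, uniformly in $r$ and $T\in[\frac12,\frac32]$. Therefore $|G|\lesssim A\kappa+B\int_0^t\kappa$. On the other hand,
\[
(1-\cP)\mathbf 1_{t\ge0}=\kappa,\qquad(1-\cP)\max\{t,0\}=\int_0^t\kappa .
\]
Hence $z=\sum_j\cP_\nu^jG$ converges absolutely and $|z|\lesssim A+Bt$. The bound on $F$ follows along characteristics.

If $z=\cP_\nu z$ is bounded for $t\le t_1$ and vanishes for $t<0$, then
\[
\int_0^{t_1}\!\!\int_\Gamma|z|\le\int_0^{t_1}\!\!\int_\Gamma|z|\,\cP^*\mathbf 1_{t\le t_1}.
\]
Since $\cP^*\mathbf 1_{t\le t_1}<1$, we get $z=0$ almost everywhere, and then everywhere by \eqref{P}.

(b) Starting from $F^0=0$, solve $(\p_t+v\cdot\nabla_x+\nu(F^j))F^{j+1}=\Qg(F^j,F^j)$. By (a) and Lemma \ref{lem:gain}, $0\le F^j\le2C_0Am_5$ on $[0,1/(CA)]$. The same two results show that the iteration contracts in the norm $\sup|F|/m_4$, because $\jv m_5=m_4$. This gives existence, uniqueness and the continuation criterion. Mass conservation follows from Green's formula and \eqref{bc}.
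\end{proof}

\subsection{Pointwise bounds from the wall flux}
We return to the domain \eqref{domain}. For $0\le a\le1$ define
\[
H_a(x)=\frac1{s+a}+\frac1{1-s+a}\ge1,\qquad \Xi(x,v)=\sum_{i=0,1}\frac{|x-p_i|}{|v\wedge(x-p_i)|}.
\]
Note that $H_0=1/h$, and that $\Xi(x,\cdot)$ is bounded in $L^{7/4}$ on unit balls, uniformly in $x$.

\begin{lemma}\label{lem:geom}
For $0\le\tau\le\tb(x,v)$,
\begin{equation}\label{geom}
H_a(x-\tau v)\le(1+C\theta|v|\Xi)H_a(x),\qquad\int_0^{\tb}H_a(x-\tau v)^2\dd\tau\le C\theta\,\Xi\,H_a(x).
\end{equation}
If $C\theta|v|\Xi\le\frac12$, then also $H_a(x-\tau v)\ge\frac12H_a(x)$.
\end{lemma}

\begin{proof}
We treat the term $1/(s+a)$; the other is symmetric. Let $\tilde x=x-\tau v$ have axial coordinate $\tilde s$. Both points lie in the cone $|x_\perp|\le2\theta s$, so $\tau|v\wedge x|=|\tilde x\wedge x|\lesssim\theta s\tilde s$. Thus $\tau\le C\theta\Xi\tilde s$ and $|s-\tilde s|\le C\theta|v|\Xi(\tilde s+a)$. This gives the two pointwise claims. If $s_{\mathbf b}$ is the axial coordinate of $\xb$, then
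\[
\int_0^{\tb}\frac{\mathrm d\tau}{(\tilde s+a)^2}=\frac{\tb}{(s+a)(s_{\mathbf b}+a)}\le\frac{C\theta\Xi}{s+a}.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:major}
Let $U\ge1$, $\|F_0\|\le U$, and let $\theta U$ be smaller than an absolute constant. Suppose $z\le UH_a$ for $0\le t<t_1$, where $t_1\le t_*$. Then for these times, with absolute constants,
\begin{equation}\label{major}
\begin{gathered}
\Qg(F,F)\lesssim U^2H_a^2\,m,\qquad F\lesssim UH_a(1+\theta U\Xi)\,m,\\
|g|\lesssim\theta U^2H_a\,\Xi\,\jv m .
\end{gathered}
\end{equation}
\end{lemma}

\begin{proof}
Fix $t_2<t_1$ and let $B=1+\sup_{t\le t_2}\|F(t)\|$. Suppose $\Qg(F,F)\le VH_a^2m$ for $t<t'$, which is vacuous if $t'=0$. For $t\le\min\{t'+B^{-2},t_2\}$ we drop the loss term, use \eqref{geom}, and use $\Qg\lesssim B^2m$ after time $t'$. This gives
\[
F\lesssim H_a\big(U+\theta(U+V)\Xi\big)m .
\]
By Lemma \ref{lem:gain}, $\Qg(F,F)\le C'(U+\theta V)^2H_a^2m$ for these times. Choose $V=4C'U^2$ and assume $\theta V\le U$. Then the hypothesis propagates in steps of length $B^{-2}$, and the first two bounds follow.

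They imply $\nu(F)\lesssim UH_a\jv$. The exponential form of Duhamel's formula gives
\[
|g|\le f\min\Big\{1,\int\nu(F)\Big\}+\int\Qg(F,F),
\]
with integrals taken along the flight. The last term is $O(\theta U^2H_a\Xi m)$ by \eqref{geom}. Also $f\lesssim UH_a(1+\theta|v|\Xi)m$, which suffices if $C\theta|v|\Xi>\frac12$. Otherwise Lemma \ref{lem:geom} gives $\int H_a\le2H_a(x)^{-1}\int H_a^2\lesssim\theta\Xi$, so that $\int\nu(F)\lesssim\theta U\Xi\jv$.
\end{proof}

\subsection{The pump coefficient}\label{sec:pump}
In the cylinder $\R\times E$, with points $(\sigma,X)$, let $\tb^0$ and $\tf^0$ be the backward and forward exit times. They depend only on $(X,v_\perp)$ and are $O(1/|v_\perp|)$. The steady collisionless flow with unit wall flux is
\[
F^0_b(\sigma,X,v)=M_{\cT_b(\sigma-\beta_v,Y_v)}(v),\qquad\beta_v=v_1\tb^0,\qquad Y_v=X-\tb^0v_\perp .
\]
Its first collisional correction, and the mean axial flux of this correction, are
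\[
g_b^0=\int_0^{\tb^0}Q(F^0_b,F^0_b)\big((\sigma,X)-\tau v,v\big)\dd\tau,\qquad J(b)=\fint\!\int_E\int_{\R^3}v_1g^0_b\dd v\dd X\dd\sigma .
\]
By Fubini's theorem,
\begin{equation}\label{J}
J(b)=\fint\!\int_E\int_{\R^3}Q(F^0_b,F^0_b)\,\psi\dd v\dd X\dd\sigma,\qquad\psi=v_1\tf^0 .
\end{equation}
The integral converges absolutely and is smooth in $(\e,b)$. The reflection $(\sigma,v_1)\to(-\sigma,-v_1)$ shows that $J$ is odd in $b$.

\begin{lemma}\label{lem:pump}
There are $k$, $\eta$ and $J_2<0$ such that $J(b)=\e^2bJ_2+O(\e^3)$, uniformly in $|b|\le1$.
\end{lemma}

\begin{proof}
\textit{Step 1: the second order term.} We have $\int Q(F,F)\psi=\iint F(v)F(u)\Psi(v,u)$, where
\[
\Psi(v,u)=\int_{\mathbb S^2}|(v-u)\cdot\omega|\,\psi(v')\dd\omega-2\pi|v-u|\psi(v).
\]
This function is odd under $(v_1,u_1)\to(-v_1,-u_1)$. Write $\cT_b=1+\e\Theta$ and $N=\p_TM_T|_{T=1}$, and expand $F^0_b(v)F^0_b(u)$ in $\e$. If a term contains $\Theta$ at no more than one of the two footpoints, then its $\sigma$-average is even, and it does not contribute. The remaining term of order $\e^2$ is $N(v)N(u)$ multiplied by
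\[
\fint\Theta(\sigma-\beta_v,Y_v)\Theta(\sigma-\beta_u,Y_u)\dd\sigma=\frac{1+b^2\eta_v\eta_u}2\cos k(\beta_v-\beta_u)+\frac b2(\eta_u-\eta_v)\sin k(\beta_v-\beta_u),
\]
where $\eta_v=\eta(Y_v)$. The cosine is even. Hence $J(b)=\e^2bJ_2+O(\e^3)$ with
\[
J_2=\frac12\int_E\iint N(v)N(u)(\eta_u-\eta_v)\sin k(\beta_v-\beta_u)\,\Psi(v,u)\dd u\dd v\dd X .
\]

\textit{Step 2: long waves.} Let $k\to0$. The gain part of $\Psi$ contributes $O(k)$. Indeed, $|\sin k(\beta_v-\beta_u)|\le k(|\beta_v|+|\beta_u|)$ and $|N|(1+|\beta_v|)\lesssim mW_{e_1}$, so Lemma \ref{lem:gain} applies, and $m\psi$ is integrable. In the loss part we may replace $\sin k(\beta_v-\beta_u)$ by $\sin k\beta_v$ with an error $O(k)$, because $\psi(v)$ and $\beta_u$ are singular in different variables.

Write $v_\perp=re$ with $e\in\mathbb S^1$, and $\tb^0=l_{\mathbf b}/r$, $\tf^0=l_{\mathbf f}/r$. For a Lipschitz, rapidly decaying function $\Phi$,
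\[
\int_0^\infty\Phi(r)\sin(\alpha/r)\dd r=\Phi(0)\,\alpha\log_+(1/|\alpha|)+O\big(|\alpha|\sup_r\langle r\rangle^2(|\Phi|+|\Phi'|)\big).
\]
We apply this with $\Phi=N(v)|v-u|$ and $\alpha=kv_1l_{\mathbf b}$. When $r=0$, the factor $N(u)|v-u|$ does not depend on the direction of $u_\perp$, while $\eta_u$ depends only on that direction and on $X$. We obtain
\[
J_2=-\pi\,\mathcal I\,\mathcal A\,k\log(1/k)+O(k),
\]
where
\begin{align*}
\mathcal I&=\int_\R\int_{\R^3}v_1^2N(v_1e_1)N(u)|v_1e_1-u|\dd u\dd v_1=\frac1{2\pi}\iint N(v)N(u)|v-u|\dd u\dd v,\\
\mathcal A&=\int_E\int_{\mathbb S^1}l_{\mathbf b}l_{\mathbf f}\Big[\fint_{\mathbb S^1}\eta(X-l_{\mathbf b}(X,e')e')\dd e'-\eta(X-l_{\mathbf b}e)\Big]\dd e\dd X .
\end{align*}

\textit{Step 3: non-vanishing.} The mass of $M_T$ is $\sqrt{2\pi/T}$, and the mean relative speed of $M_T$ and $M_{T'}$ is $\sqrt{8(T+T')/\pi}$. Therefore
\[
2\pi\mathcal I=\p_T\p_{T'}\Big[4\sqrt{2\pi}\,\Big(\frac1T+\frac1{T'}\Big)^{1/2}\Big]_{T=T'=1}=-\frac{\sqrt\pi}2\ne0 .
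\]
Next, $l_{\mathbf b}l_{\mathbf f}=(1-q(X))/q(e)$. With $\bar q=\fint_{\mathbb S^1}1/q$ this gives
\[
\mathcal A=\int_E\int_{\mathbb S^1}(1-q(X))\,\eta(X-l_{\mathbf b}e)\Big[\bar q-\frac1{q(e)}\Big]\dd e\dd X .
\]
Substitute $X=Y+le$, where $Y\in\p E$ and $0<l<L=|\nabla q(Y)\cdot e|/q(e)$. Then $\mathrm dX=|n\cdot e|\dd l\dd S_Y$ and $1-q(X)=q(e)\,l(L-l)$. Hence
\[
\mathcal A=\frac16\int_{\p E}\eta(Y)|\nabla q(Y)|^3\int_{n(Y)\cdot e<0}\frac{(n\cdot e)^4}{q(e)^2}\Big[\bar q-\frac1{q(e)}\Big]\dd e\dd S_Y .
\]
At $Y=(2,0)$ we have $q(e)=1-\frac34(n\cdot e)^2$. Both $(n\cdot e)^4/q(e)^2$ and $1/q(e)$ are strictly increasing functions of $(n\cdot e)^2$. By Chebyshev's integral inequality the inner integral is negative there. So $\mathcal A\ne0$ if $\eta$ is a bump supported near $(2,0)$. We fix $k$ so small that $J_2\ne0$, and change the sign of $\eta$ if necessary.
\end{proof}

From now on $k$ and $\eta$ are fixed, and $\e$ is so small that $J(1)\le\frac12\e^2J_2<0$ and $|J(b)|\le2|J(1)|$. We shall also need the coefficients
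\begin{align*}
D&=\frac12\int_{\p E}\int_{n\cdot v<0}(v_1\tf^0)^2M_1\,|n\cdot v|\dd v\dd S\in(0,\infty),\\
\lambda_0(b)&=\fint\!\int_{\p E}\int_{n\cdot v<0}\tf^0M_{\cT_b}|n\cdot v|\dd v\dd S\dd\sigma=\fint\!\int_E\int_{\R^3}F^0_b\dd v\dd X\dd\sigma .
\end{align*}
The value of $D$ is unchanged if $M_1$ is replaced by $M_T$, since $v_1\tf^0$ is homogeneous of degree zero. We set
\begin{equation}\label{coef}
\gamma=\frac{|J(1)|}D,\qquad\lambda(s)=\frac{\lambda_0(b(s))}D,\qquad c(s)=\frac{J(b(s))}{J(1)} .
\end{equation}
Then $\gamma\gtrsim\e^2$, $|c|\le2$, and $c=\pm1$ where $b=\pm1$. Also $\Lambda^{-1}\le\lambda\le\Lambda$ for an absolute constant $\Lambda$.

\section{Uniform-in-scale H\"older estimate and the slender limit}\label{sec:holder}

\subsection{Rescaling}
Let $R\in\{1,\frac12,\frac14,\dots\}$. The function $RF(Rt,Rx,v)$ solves \eqref{F}--\eqref{bc} in the domain \eqref{domain} with
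\[
h(s)=s(1-Rs),\qquad0<s<1/R .
\]
The temperature has the form \eqref{TW}, again with $h\phi'=1$, and with the profile $b(Rs)$. We call this a \emph{frame of type I}. If we first reflect $(s,v_1)\to(1-s,-v_1)$, the profile is $-b(1-Rs)$, and we obtain a \emph{frame of type II}.

We keep the letters $F,z,h,b,\phi,\lambda,c$ in every frame. The quantity $hz$, the bound $\|F_0\|\le A$, and the estimates \eqref{geom} and \eqref{major} with $H_0=1/h$ are all preserved. We only examine $0<s<1$. There the profile depends only on the type and on whether $R=1$. For type II we have $b=-1$ on $(0,\frac12]$.

In this section $I$ is a compact subinterval of $(0,1)$. Constants may depend on $I$ but not on the frame. For $P=(t,y)$ and $P'=(t',y')$ in $\R\times\Gamma$, with axial coordinates $s$ and $s'$, let
\[
d(P,P')=\theta+|s-s'|+|\theta(t-t')|^{1/2}.
\]

\subsection{Preparation: flights from the wall}

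\begin{lemma}\label{lem:chord}
There is an absolute constant $K_0$ with the following property. Let $y\in\Gamma$ with $s\in I$. If $|v_\perp|\ge K_0\theta|v|$, then $|n\cdot v|\lesssim|v_\perp|$, and the flight with velocity $v$ which starts or ends at $y$ lasts for the time
\begin{equation}\label{chord}
\frac{|\nabla\xi(y)\cdot v|}{q(v_\perp)}\Big(1+O\Big(\frac{\theta^2|v|^2}{|v_\perp|^2}\Big)\Big)\lesssim\frac{\theta h}{|v_\perp|}.
\end{equation}
At its other endpoint, $h$ is at least $h(y)/2$. The remaining velocities satisfy
\begin{equation}\label{axial}
\int_{n\cdot v>0,\ |v_\perp|<K_0\theta|v|}\Big(1+\frac1{h(\xb)}\Big)m\,(n\cdot v)\dd v\lesssim\theta^3 .
\end{equation}
\end{lemma}

\begin{proof}
We have $|\nabla\xi|\lesssim\theta h$, $|n_1|\lesssim\theta$, $|h'|\le1$ and $|(h^2)''|\le2$. If $y+\tau v\in\p\Omega$, then Taylor's formula gives
\[
0=\tau\,\nabla\xi(y)\cdot v+\tau^2\big(q(v_\perp)-\kappa\theta^2v_1^2\big)\quad\text{with }|\kappa|\le1 .
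\]
This proves \eqref{chord}. The axial displacement is at most $Ch/K_0\le h/2$ for $K_0$ large.

In \eqref{axial} we have $|n\cdot v|\lesssim\theta|v|$, and $v$ lies in a double cone of aperture $O(\theta)$. By \eqref{geom}, $1/h(\xb)\lesssim1+\theta|v|\Xi$. The integral of this function over the directions in that cone is $O(\theta^2)$.
\end{proof}

Let $\theta\le\ell\le1$, $\delta=\theta/\ell$, and $P_0=(t_0,y_0)$. We shall consider functions satisfying
\begin{equation}\label{growth}
|\zeta(P)|\lesssim\Big(1+\frac1{h(y)}\Big)\min\Big\{1+\frac{d(P,P_0)}\ell,\ \frac1\ell\Big\}^{1/2}\qquad\text{for }t\le t_0 .
\end{equation}
Let $P$ have $t\le t_0$, $s\in I$ and $d(P,P_0)\lesssim\ell$, and let $K_0\theta\le\varkappa\le1$. Then
\begin{equation}\label{tail}
\int_{n\cdot v>0,\ |v_\perp|\le\varkappa\jv}|\zeta(t-\tb,\xb)|M_W(\xb,v)(n\cdot v)\dd v\lesssim\varkappa^3+\varkappa^{5/2}\delta^{1/2}+\theta^3\ell^{-1/2}.
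\end{equation}
Indeed, for $|v_\perp|\ge K_0\theta|v|$ the integrand is at most $C(1+\delta\jv/|v_\perp|)^{1/2}|v_\perp|m$ by \eqref{chord}. For the other velocities we use \eqref{axial}.

The next lemma concerns a sequence of frames with $\theta=\theta_j\to0$ and $R_j\to R\in[0,1]$, base points $P_j=(t_j,y_j)$, and scales $\ell=\ell_j$. The index $j$ is often omitted. We allow two regimes.
\begin{itemize}
\item[(A)] $\ell=1$, the profile $b$ on $(0,1)$ does not depend on $j$, and $(\st,\sx)=(\theta(t-t_j),s)$.
\item[(B)] $\ell\to0$, $\theta/\ell\to0$, $s_j\in I$, and $(\st,\sx)=(\theta(t-t_j)/\ell^2,(s-s_j)/\ell)$. The values $h(s_j)$ and $b(s_j)$ converge.
\end{itemize}

\begin{lemma}\label{lem:diff}
Suppose that $\zeta_j$ satisfy \eqref{growth} around $P_j$, uniformly in $j$. Suppose that they converge locally uniformly to a continuous function $\zeta(\st,\sx)$ on an open set $\mathcal O\subset\{\st<0\}$, with $\mathcal O\subset\{0<\sx<1\}$ in regime \textup{(A)}. Let $\varphi\in C_c^\infty(\mathcal O)$ and $\varphi_j(t,s)=\varphi(\st,\sx)$. Then
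\[
\frac1{\theta^2\ell}\iint(\cP\zeta_j-\zeta_j)\varphi_j\dd S\dd t\to\iint\zeta\,\big[\lambda_0(b)h^2\p_\st\varphi+D\,\p_\sx(h^3\p_\sx\varphi)\big]\dd\sx\dd\st .
\]
In regime \textup{(B)}, $h$ and $b$ stand for their constant limiting values.
\end{lemma}

\begin{proof}
The integral equals $\iint\zeta_j(\cP^*-1)\varphi_j$. With $Y=y_\perp/\theta h(s)\in\p E$, the measure is
\[
\mathrm dS\dd t=(1+o(1))\,h\ell^3\dd S_Y\dd\sx\dd\st .
\]
Since $\theta^2\ell=\ell^3\delta^2$, we need $(\cP^*-1)\varphi_j$ up to $o(\delta^2)$. Take $\varkappa=\delta^{3/4}$ and $\mathcal V=\{|v_\perp|>\varkappa\jv\}$.

\textit{Velocities outside $\mathcal V$.} They have probability $O(\varkappa^3)$, which controls the term containing $\varphi_j(t,y)$. In the term containing $\varphi_j(t+\tf,\xf)$ we change variables to the endpoint of the flight and use \eqref{tail}. The total is $O(\ell^3(\delta^{9/4}+\theta^3\ell^{-1/2}))=o(\ell^3\delta^2)$.

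\textit{Velocities in $\mathcal V$.} Let $\Delta=v_1\tf$. By \eqref{chord}, $|\Delta|/\ell+\theta\tf/\ell^2\lesssim\delta^{1/4}$ for flights that start or end in the support of $\varphi_j$. So only a small neighborhood of that support is involved. Write $\mathbb E$ for integration against $M_W|n\cdot v|\dd v$ over $\mathcal V\cap\{n\cdot v<0\}$. By Taylor's formula this part of $(\cP^*-1)\varphi_j$ is
\[
\frac\theta{\ell^2}\mathbb E[\tf]\,\p_\st\varphi+\frac1\ell\mathbb E[\Delta]\,\p_\sx\varphi+\frac1{2\ell^2}\mathbb E[\Delta^2]\,\p_\sx^2\varphi+O(\delta^{1/4})\frac{\theta\,\mathbb E[\tf]+\mathbb E[\Delta^2]}{\ell^2}.
\]
By \eqref{chord}, $\tf/(\theta h)\to\tf^0$, with the bound $C/|v_\perp|$. Since $|n\cdot v|\lesssim|v_\perp|$, dominated convergence applies to $\mathbb E[\tf]$ and $\mathbb E[\Delta^2]$. Thus the last term is $o(\delta^2)$. After integration in $Y$ and averaging over the fast phase $\phi(s)/\theta$, the first and third terms give $\lambda_0h^2\p_\st\varphi$ and $Dh^3\p_\sx^2\varphi$.

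For the second term, \eqref{chord} and $|n_1|\lesssim\theta$ give, on $\mathcal V$,
\[
\Delta\,|n\cdot v|\,\mathbf 1_{n\cdot v<0}=|\nabla\xi|\frac{v_1(n_\perp\cdot v_\perp)_-^2}{q(v_\perp)}+O\Big(\frac{\theta^2|v|^2}{|v_\perp|}\Big).
\]
The leading part is odd in $v_1$, so $\mathbb E[\Delta]=O(\theta^2)$. In regime (B) the second term is therefore $o(\delta^2)$. In regime (A), along a subsequence, it gives $B(\sx)\p_\sx\varphi$ for some locally bounded $B$ which does not depend on $\zeta_j$. Apply the resulting formula to $\zeta_j\equiv1$, for which the left side is zero. We get $B=(Dh^3)'$, which completes the proof.
\end{proof}

\subsection{The H\"older estimate}

\begin{proposition}\label{prop:holder}
In any frame, let $-\infty\le t_0<t_1$ and $\mathcal Q=\{t_0\le t\le t_1,\ s\in I\}\subset\R\times\Gamma$. Suppose that $|\zeta|\le N/h$ for $t\le t_1$, and that $G=\zeta-\cP\zeta$ satisfies
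\begin{equation}\label{source}
|G|\le N\theta\ \text{ on }\mathcal Q,\qquad\Big|\iint G\varphi\dd S\dd t\Big|\le N\theta^3\iint(|\p_t\varphi|+|\p_s\varphi|)\dd s\dd t
\end{equation}
for all smooth $\varphi(t,s)$ compactly supported in the interior of $\mathcal Q$. Let
\[
r(P)=\min\{\operatorname{dist}(s,\p I),\ (\theta(t-t_0))^{1/2}\}.
\]
Then for $P,P'\in\mathcal Q$,
\[
\min\{r(P),r(P')\}^{1/2}\,|\zeta(P)-\zeta(P')|\le C(I,N)\,d(P,P')^{1/2}.
\]
\end{proposition}

\begin{proof}
The best constant $S$ in this inequality is finite, because $d\ge\theta$. Suppose $S_j\to\infty$ along a sequence of examples. Choose pairs $P_j,P_j'$ with $t_j'\le t_j$ which realize at least $S_j/2$. Put $\ell=d(P_j,P'_j)$ and $r_j=r(P_j)$. Since $\zeta$ is bounded on $\mathcal Q$, we have $\ell/r_j\to0$. In particular $\theta\le\ell\to0$. Define
\[
\zeta_j=\frac{\zeta-\zeta(P_j)}{\omega_j},\qquad\omega_j=S_j\Big(\frac\ell{r_j}\Big)^{1/2}\ge S_j\ell .
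\]
Then $\zeta_j(P_j)=0$ and $|\zeta_j(P_j')|\ge\frac12$. For points with times at most $t_j$ and within distance $r_j/2$ of $P_j$,
\begin{equation}\label{twopoint}
|\zeta_j(P)-\zeta_j(P')|\le2\big(d(P,P')/\ell\big)^{1/2}.
\end{equation}
Together with $|\zeta|\le N/h$ for the more distant points, this gives \eqref{growth}. After passing to a subsequence there are two cases.

\textit{Case 1: $\theta/\ell\to0$.} By \eqref{twopoint}, $\zeta_j$ converges locally uniformly in the variables of regime (B). The limit $\zeta_\infty(\st,\sx)$ is defined for $\st\le0$, is not constant, and is $O((1+|\sx|+|\st|^{1/2})^{1/2})$. By \eqref{source},
\[
\frac1{\theta^2\ell}\Big|\iint(\cP\zeta_j-\zeta_j)\varphi_j\Big|\lesssim\frac{N\ell}{\omega_j}\to0 .
\]
By Lemma \ref{lem:diff}, $\zeta_\infty$ solves a heat equation with constant coefficients. An ancient solution with this growth is constant, which is a contradiction.

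\textit{Case 2: $\ell\lesssim\theta$.} Let $w=\theta h(s_j)$ and use the variables $\st=(t-t_j)/w$, $\sigma=(s-s_j)/w$ and $Y$. Along a subsequence the wall converges to $\R\times\p E$, and its temperature converges to a translate of some $\cT_b$. Let $\cP_\infty$ be the operator \eqref{P} of this cylinder. Along a further subsequence $\zeta_j$ converges weakly-$*$ on bounded subsets of $\{\st\le0\}$, to some $\zeta_\infty$.

Along any convergent sequence of points, the probability kernels in \eqref{P} converge almost everywhere, hence in $L^1$ by Scheff\'e's lemma. Their tails against $|\zeta_j|$ are uniformly small by \eqref{tail}. So $\cP\zeta_j\to\cP_\infty\zeta_\infty$ locally uniformly. Since $|\zeta_j-\cP\zeta_j|\le N\theta/\omega_j\to0$, the functions $\zeta_j$ converge locally uniformly as well. Thus $\zeta_\infty=\cP_\infty\zeta_\infty$ is continuous and not constant, and by \eqref{twopoint},
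\begin{equation}\label{sublin}
|\zeta_\infty(P)-\zeta_\infty(P')|\lesssim(1+|\sigma-\sigma'|+|\st-\st'|)^{1/2}.
\end{equation}
The kernel of $\cP_\infty$ is positive almost everywhere in the past, since $E$ is strictly convex. It is also continuous with values in $L^1$.

Let $\mathsf e$ be a translation which goes backward in time and moves $\sigma$ by a whole number of periods. Then $u=\zeta_\infty\circ\mathsf e-\zeta_\infty$ is bounded and satisfies $u=\cP_\infty u$. Choose $P_i$ with $u(P_i)\to\sup u$, and translate $u$ so that $P_i$ lies in one period of $\{\st=0\}$. The translates are equicontinuous. A limit of them attains its maximum at a point of $\{\st=0\}$, so it equals $\sup u$ on $\{\st\le0\}$. Along this subsequence, for each $l\in\mathbb N$,
\[
\zeta_\infty(\mathsf e^lP_i)-\zeta_\infty(P_i)\to l\sup u .
\]
By \eqref{sublin}, $\sup u=0$. In the same way $\inf u=0$. So $\zeta_\infty$ is independent of time and periodic in $\sigma$. It then attains its maximum, and is constant. This is again a contradiction.
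\end{proof}

\subsection{The slender limit}
In this subsection we assume, in the frames under consideration and for fixed $1\le A\le U$, that
\begin{equation}\label{boot}
\|F_0\|\le A,\qquad hz\le U\quad\text{on }[0,t_1],\qquad t_1<t_* .
\end{equation}
Constants may now depend on $U$. By \eqref{major}, $\int|g|\jv\dd v\lesssim\theta$ for $s\in I$. A cross-section has area $O(\theta^2)$. So \eqref{div} shows that $G_1$ satisfies \eqref{source} with $t_0=-\infty$.

If $\theta t\ge\tau>0$, then $\tb>t$ forces either $|v_\perp|<K_0\theta|v|$ or $|v_\perp|\lesssim\theta^2/\tau$. By Lemma \ref{lem:chord},
\begin{equation}\label{G0}
0\le G_0\le C_\tau\theta^3\qquad\text{for }\theta t\ge\tau,\ s\in I .
\end{equation}
Since $\int|\varphi|\dd s\le\int|\p_s\varphi|\dd s$, the function $G_0$ also satisfies \eqref{source} for these times.

\begin{lemma}\label{lem:initial}
There is $\tau_0=\tau_0(U,I)>0$ such that, for $\theta$ small, \eqref{boot} implies
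\[
z\le C_0A+1\qquad\text{for }t\le\min\{2\tau_0/\theta,t_1\},\ s\in I .
\]
\end{lemma}

\begin{proof}
Let $z^{\rm lin}$ be the wall flux of the collisionless solution with the same datum. In the frame, $0\le z^{\rm lin}\le C_0AR\le C_0A\min\{1,1/h\}$ by Lemma \ref{lem:local}. The difference $\zeta=z-z^{\rm lin}$ vanishes for $t<0$ and solves $\zeta-\cP\zeta=G_1$. Proposition \ref{prop:holder}, with $t_0=-\infty$ and a slightly larger interval, gives $|\zeta|\lesssim(\theta+(\theta t)^{1/2})^{1/2}$ for $s\in I$.
\end{proof}

\begin{proposition}\label{prop:limit}
Consider solutions satisfying \eqref{boot} on $[0,t_j]$, in frames with $\theta_j\to0$, $R_j\to R$, and the same profile $b$ on $(0,1)$. Let $L>0$ and $\inf_j\theta_jt_j>L$. Then along a subsequence
\[
\gamma\,z\Big(t_j-\frac{L-t}{\theta_j},\,y\Big)\to Z(t,s),
\]
uniformly for $0\le t\le L$ and $s$ in compact subsets of $(0,1)$. The limit is locally H\"older continuous on $[0,L]\times(0,1)$ and satisfies $0\le hZ\le\gamma U$. It solves \eqref{limit} in distributions, with $h=s(1-Rs)$ and the coefficients \eqref{coef}. If $R_j=1$, then for $0<t<L$,
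\begin{equation}\label{mass}
\int_0^1\lambda h^2Z\dd s=\frac{\gamma|E|}{30D}\lim_j\bar\rho_j .
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{wall}, \eqref{G0} and Proposition \ref{prop:holder}, a subsequence of the fluxes converges to a locally H\"older function $z_\infty(t,s)$. Test \eqref{wall} with a function $\varphi_j$ as in regime (A), and divide by $\theta^2$. Lemma \ref{lem:diff} gives the limit of the left side. The term $G_0$ contributes $o(1)$ by \eqref{G0}. In \eqref{div}, the term $g\,\p_t\varphi_j$ contributes $O(\theta)$. It remains to show that, weakly in $(t,s)$,
\begin{equation}\label{drift}
\theta^{-3}\iint v_1g\dd x_\perp\dd v\rightharpoonup h^3z_\infty^2J(b).
\end{equation}

Fix $t\in(0,L)$, $s\in(0,1)$, $X\in E$, and $v$ with $v_\perp\ne0$. Let $w=\theta h(s)$ and $x=(s,wX)$. Pass to any subsequence along which $\phi(s)/\theta\to\sigma$ modulo the period. Dilate space and time by $1/w$ around $x$ and the time corresponding to $t$. Then the domain converges to $\R\times E$, and $\tb/w\to\tb^0$.

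Consider any point of the cylinder, any bounded dilated time, and any velocity $u$ with $u_\perp\ne0$. There $f\to z_\infty(t,s)F^0_{b(s)}$, and $g=O(\theta)$ by \eqref{major}. So $F\to z_\infty F^0_{b(s)}$ for almost every velocity. By \eqref{major}, $F$ is the sum of a part bounded by $Cm$ and a part bounded by $C\theta\,\Xi\,m$. The second part contributes $O(\theta)$ to $\Qg$ and to $\nu$, by Lemma \ref{lem:gain}. Dominated convergence applies to the first. Hence $Q(F,F)(v)\to z_\infty^2Q(F^0_b,F^0_b)(v)$ boundedly along the flight through $(x,v)$. Since the subsequence was arbitrary,
\[
\frac g{\theta h}-z_\infty^2\,g^0_{b(s)}\Big(\frac{\phi(s)}\theta,X,v\Big)\to0 .
\]
By \eqref{major}, $v_1g/\theta$ is uniformly integrable in $v$. We may therefore integrate in $(X,v)$ and average over the fast phase. This proves \eqref{drift}.

We have shown that
\[
\p_t(\lambda_0h^2z_\infty)=\p_s\big(h^3(D\,\p_sz_\infty-J(b)z_\infty^2)\big),
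\]
which is \eqref{limit} for $Z=\gamma z_\infty$.

If $R_j=1$, the convergence of $F$ just proved gives $\theta^{-2}\iint F\dd x\dd v\to\int_0^1\lambda_0h^2z_\infty\dd s$. Here the regions near the tips are uniformly negligible, because $\int F\dd v\lesssim1/h$. Since mass is conserved and $|\Omega|=\theta^2|E|/30$, this is \eqref{mass}.
\end{proof}

\section{Estimates for the limit equation}\label{sec:pde}
Let $Z\ge0$ be a locally H\"older solution of \eqref{limit} on $[0,L]\times(0,1)$, of type I or II, with $hZ$ bounded. \emph{No constant in this section depends on the bound for $hZ$.} Define
\[
\cM(t,s)=\int_0^s\lambda h^2Z\dd s' .
\]
Cutting off a test function at $s\sim r$ produces an error $O(r)$ in the weak form of \eqref{limit}, because $Z=O(1/s)$. So for $\varphi\in C^2_c([0,1))$,
\begin{equation}\label{weak}
\frac{\mathrm d}{\mathrm dt}\int\varphi\,\lambda h^2Z\dd s=\int\big[Z(h^3\varphi')'-c\,h^3\varphi'Z^2\big]\dd s .
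\end{equation}
Taking $\varphi$ constant near $0$, we obtain
\begin{equation}\label{M}
\p_t\cM=h^3(\p_sZ+cZ^2),\qquad Z=\frac{\p_s\cM}{\lambda h^2}.
\end{equation}
Thus $\p_t\cM-(h/\lambda)\p_s^2\cM$ is locally H\"older continuous. By the interior Schauder theory \cite{LSU}, $\p_t\cM$ and $\p_s^2\cM$ are continuous on $(0,L]\times(0,1)$.

\subsection{Bounds on the mass flux}

\begin{lemma}\label{lem:cap}
There is an absolute constant $C_1$ with the following property. For type I and $t\le t'$,
\begin{equation}\label{capI}
\cM(t',\tfrac14)\le\cM(t,\tfrac12)+C_1(t'-t),\qquad\cM(t',\tfrac34)\ge\cM(t,\tfrac12)-C_1(t'-t).
\end{equation}
For type II,
\begin{equation}\label{capII}
\cM(t,\tfrac14)\le C_1+\min\{16\cM(0,\tfrac12),\ C_1/t\}.
\end{equation}
\end{lemma}

\begin{proof}
For type I, we have $c=-1$ on $[1.93/4,1.96/4]$ and $c=1$ on $[\frac12,\frac34]$. Let $\varphi$ decrease from $1$ to $0$ inside one of these intervals, with $\varphi'=-\chi^2$ and $\chi$ smooth. By Young's inequality,
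\[
|Z(h^3\varphi')'|\le h^3|\varphi'|Z^2+\frac{((h^3\varphi')')^2}{4h^3|\varphi'|},
\]
and the last term is bounded. So the right side of \eqref{weak} is at most $C_1$ for the first interval, and at least $-C_1$ for the second. This gives \eqref{capI}.

For type II, $c=-1$ on $(0,\frac12]$. Take $\varphi=(1-2s)_+^4$ and $\mathcal Y=\int\varphi\lambda h^2Z$. Young's inequality and then the Cauchy--Schwarz inequality give
\[
\mathcal Y'\le C-\frac12\int h^3|\varphi'|Z^2\le C-\frac{\mathcal Y^2}C .
\]
Hence $\mathcal Y(t)\le C+\min\{\mathcal Y(0),C/t\}$. Finally, $\cM(t,\frac14)\le16\mathcal Y(t)$ and $\mathcal Y(0)\le\cM(0,\frac12)$.
\end{proof}

\subsection{Large mass cannot persist}

\begin{lemma}\label{lem:crit}
There are absolute constants $\cM_*$ and $\tau_1\ge1$ such that no solution of type I satisfies $\cM(t,\frac34)\ge\cM_*$ on a time interval of length $\tau_1$.
\end{lemma}

\begin{proof}
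Suppose that one does. On $(0,\frac34]$ we have $s/4\le h\le s$.

We use the following comparison principle. Let $\underline\cM=\int_{s_0}^s\lambda h^2\underline Z$ on $[s_0,\frac34]$. Suppose that $\underline\cM\le\cM$ initially, that $\underline\cM(t,\frac34)\le\cM_*$, and that
\begin{equation}\label{sub}
\p_t\underline\cM<h^3(\p_s\underline Z+c\underline Z^2)\qquad\text{wherever }\underline\cM>0 .
\end{equation}
Then $\underline\cM\le\cM$. Indeed, let $\delta>0$ and consider a first contact between $\underline\cM-\delta$ and $\cM$. It is an interior point with $\underline\cM>0$. There $\underline Z=Z$, $\p_s\underline Z\le\p_sZ$ and $\p_t\underline\cM\ge\p_t\cM$. This contradicts \eqref{M} and \eqref{sub}.

\textit{Step 1: the gas reaches the tip.} Take $s_0=0$, $\kappa=1/(50\Lambda)$, and
\[
\underline Z=\tfrac1{16}\big(s-\tfrac34+\kappa t\big)_+,\qquad0\le\kappa t\le\tfrac74 .
\]
Then $\underline Z\le\frac18$, so the right side of \eqref{sub} is at least $h^3/32\ge s^3/2048$. The left side is at most $\kappa\Lambda s^3/48=s^3/2400$. At the final time $\underline Z\ge\frac1{16}$. So if $\cM_*\ge\Lambda$, then at that time $\cM\ge\frac1{16}\int_0^s\lambda h^2$. We take this time as the new origin.

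\textit{Step 2: compression.} Let $s_0=2^{-i}$, $i\ge2$. On each dyadic interval, $c=1$ on the first nine tenths and $c\ge-2$ on the rest. Hence $\int_{s_0}^sc\ge\frac12(s-s_0)$. Take $\underline Z=1/\Sigma$, where
\[
\Sigma=a(t)+\int_{s_0}^s\big(c-\tfrac14\big)\dd s',\qquad a+\tfrac14(s-s_0)\le\Sigma\le a+2(s-s_0),
\]
and $a(t)$ decreases from $16$ to $s_0^2$. The initial ordering holds by Step 1. We compute
\[
h^3(\p_s\underline Z+c\underline Z^2)=\frac{h^3}{4\Sigma^2}\ge2^{-10}\frac{s^3}{(a+s)^2}.
\]
For $s_0\le s'\le s$ we have $\frac{s'}{a+s'-s_0}\le(1+\frac{s_0}a)\frac s{a+s}$. Therefore
\[
\p_t\underline\cM=|\dot a|\int_{s_0}^s\frac{\lambda h^2}{\Sigma^2}\le16\Lambda|\dot a|\Big(1+\frac{s_0}a\Big)^2\frac{s^3}{(a+s)^2}.
\]
So \eqref{sub} holds if $\dot a=-2^{-15}\Lambda^{-1}(1+s_0/a)^{-2}$. The duration of this step is
\[
2^{15}\Lambda\int_{s_0^2}^{16}\Big(1+\frac{s_0}a\Big)^2\dd a\le34\cdot2^{15}\Lambda .
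\]
Also
\[
\underline\cM(t,\tfrac34)\le4\Lambda\int_{s_0}^{3/4}\frac{s^2\dd s}{s_0^2+s-s_0}\lesssim1 .
\]
Both bounds are independent of $s_0$. They determine $\tau_1$ and $\cM_*$.

At the end of the step,
\[
\cM(t,2s_0)\ge\frac{s_0^2}{16\Lambda}\int_0^{s_0}\frac{\mathrm dr}{s_0^2+2r}\gtrsim s_0^2\log\frac1{s_0}.
\]
But $\cM(t,s)=O(s^2)$ uniformly in $t$, because $hZ$ is bounded. Letting $s_0\to0$ gives a contradiction.
\end{proof}

\subsection{From mass to pointwise bounds}

\begin{lemma}\label{lem:grad}
Let $I$ and $I'$ be compact subintervals of $(0,1)$, with $I$ in the interior of $I'$. Suppose $\cM\le K$ on $[\max\{0,L-1\},L]\times I'$. If $L<1$, suppose also that $Z(0,\cdot)\le K$ on $I'$. Then $Z(L,\cdot)\le C(K,I,I')$ on $I$.
\end{lemma}

\begin{proof}
We double the variables, as in Kruzhkov \cite{Kr}. On $I'$, equation \eqref{M} reads
\[
\p_t\cM=\frac h\lambda\p_s^2\cM+O(1+|\p_s\cM|^2),\qquad \frac h\lambda\ge a_0>0 .
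\]
Let $s_*\in I$, $r_1=\frac12\operatorname{dist}(I,\p I')$, and $\omega(r)=K_1^{-1}\log(1+K_2r)$, so that $\omega''=-K_1\omega'^2$. Consider
\[
\Phi=\cM(t,s)-\cM(t,s')-\omega(s-s')-K\Big[\frac{(s-s_*)^2}{r_1^2}+L-t\Big]
\]
for $|s-s_*|\le r_1$, $0\le s-s'\le r_0\le r_1$, and $\max\{0,L-1\}\le t\le L$.

At a maximum which is off the parabolic boundary, we have
\begin{gather*}
\p_s\cM(t,s')=\omega',\qquad\p_s\cM(t,s)=\omega'+O(1),\\
\p_s^2\cM(t,s)\le\omega''+C,\qquad\p_s^2\cM(t,s')\ge-\omega'',\qquad\p_t\cM(t,s)-\p_t\cM(t,s')\ge-K .
\end{gather*}
Hence $2a_0K_1\omega'^2\le C(1+\omega'^2)$, where $C$ depends only on $K,I,I'$. Choose $K_1=C/a_0$. Then $\omega'\le1$ at such a maximum.

If $K_2r_0\ge1$, then $\omega'\ge1/(2K_1r_0)$ on $[0,r_0]$. Choose $r_0$ so small that this exceeds $1+\Lambda K$. Then choose $K_2\ge1/r_0$ so large that $\omega(r_0)\ge K$. Now the maximum must lie on the parabolic boundary, where $\Phi\le0$. Taking $t=L$, $s=s_*$ and $s'\to s_*$ gives $\p_s\cM(L,s_*)\le K_2/K_1$.
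\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}
Fix $\e$ and $A$. In Step 1 we improve the bound \eqref{boot}. In Step 2 we propagate it up to $t_*$. In Step 3 we bound $t_*$, and in Step 4 we identify the quantity which blows up.

\textit{Step 1: improving the bound.} We claim that there is $U_0=U_0(\e,A)\ge A$ with the following property. For every $U\ge U_0$ and all $\theta$ small enough, depending on $\e,A,U$,
\begin{equation}\label{improve}
\text{\eqref{boot} implies }\ hz\le U_0\ \text{ on }[0,t_1].
\end{equation}
The constant $U_0>C_0A+1$ will be chosen below, independently of $U$. Suppose that \eqref{improve} fails at points $(t_j,y_j)$, along a sequence $\theta_j\to0$. After passing to a subsequence, we are in one of two situations.
\begin{itemize}
\item[(i)] The axial coordinate of $y_j$ lies in $I=[\frac18,\frac78]$. We use the original frame and $I'=[\frac1{16},\frac{15}{16}]$.
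\item[(ii)] There are frames, at the nearer tip, in which the axial coordinate of $y_j$ lies in $I=[\frac1{16},\frac18]$. We may assume that they have the same type and profile, and that $R_j$ converges. We take $I'=[\frac1{32},\frac14]$.
\end{itemize}
In the chosen frame $h(y_j)\le1$, so $z(t_j,y_j)>U_0$. Let $\tau_0$ be given by Lemma \ref{lem:initial} for the interval $[\frac1{32U},\frac{15}{16}]$. That lemma forces $\theta_jt_j>2\tau_0$. Along a subsequence let
\[
L=\lim_j\min\{\theta_jt_j-\tau_0,\ \tau_1+1\}>0,
\]
and let $Z$ be given by Proposition \ref{prop:limit}. Below, $K$ denotes constants which depend on $\e$ and $A$ but not on $U$.

If $L<\tau_1+1$, the time window starts at $(\tau_0+o(1))/\theta_j$. Then $Z(0,\cdot)\le\gamma(C_0A+1)$ on $[\frac1{32U},\frac{15}{16}]$. Below that interval we use $hZ\le\gamma U$. Thus
\begin{equation}\label{start}
Z(0,\cdot)\le K\ \text{ on }I',\qquad\cM(0,\tfrac12)\le K\qquad\text{if }L<\tau_1+1 .
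\end{equation}

We claim that $\cM\le K$ on $[\max\{0,L-1\},L]\times I'$. In situation (i) this follows from \eqref{mass}. In situation (ii) with $L<\tau_1+1$, it follows from \eqref{start} and Lemma \ref{lem:cap}. In situation (ii) with $L=\tau_1+1$ and type II, it follows from \eqref{capII}, since $L-1\ge1$.

There remains situation (ii) with $L=\tau_1+1$ and type I. By Lemma \ref{lem:crit} there is $t\le\tau_1$ with $\cM(t,\frac34)<\cM_*$. The second inequality in \eqref{capI} gives $\cM(0,\frac12)\le\cM_*+C_1\tau_1$. The first inequality then bounds $\cM(\cdot,\frac14)$ on $[0,L]$. The claim is proved.

Lemma \ref{lem:grad} now gives $Z(L,\cdot)\le K'$ on $I$, with $K'$ independent of $U$. Hence $\limsup_jz(t_j,y_j)\le K'/\gamma$. This is a contradiction if $U_0>K'/\gamma$, and \eqref{improve} follows.

\textit{Step 2: the bound holds up to $t_*$.} Let $U=C_2U_0$, where $C_2$ is a large absolute constant, and take $\theta$ small. Let $[0,t_1)$ be the largest subinterval of $[0,t_*)$ of this form on which $hz\le U$; it may be empty. By \eqref{improve}, $hz\le U_0$ there, so \eqref{major} holds there with $U_0$ in place of $U$.

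Suppose $t_1<t_*$. Let $B$ bound $\|F(t)\|$ up to a time slightly beyond $t_1$. For $t\le t_1+\delta$ we drop the loss term and separate the times before and after $t_1$. As in Lemma \ref{lem:major},
\[
F\lesssim\frac{U_0}h(1+\theta U_0\Xi)\,m+B\,m\,\mathbf 1_{\tb\le\delta}+B^2\delta\,m .
\]
Integrating over the outgoing velocities,
\[
z\le\frac{CU_0}h+CB\int_{n\cdot v>0,\ \tb\le\delta}m\,(n\cdot v)\dd v+CB^2\delta .
\]
As $\delta\to0$, the last two terms tend to zero uniformly on compact subsets of $\Gamma$. Near the tips we have $hz\lesssim hB$, which is at most $U$. If $C_2\ge2C$, it follows that $hz\le U$ on $[0,t_1+\delta]$ for small $\delta$. This contradicts the choice of $t_1$. Therefore
\begin{equation}\label{global}
hz\le U\qquad\text{on }[0,t_*).
\end{equation}
Now \eqref{tipbound} follows from \eqref{major}.

\textit{Step 3: the lifespan is finite.} Since $\gamma\gtrsim\e^2$, we can choose $C_*\ge\tau_1+2$, independent of $\e$ and $A$, such that
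\[
\frac{\gamma|E|}{30D}\,C_*\e^{-2}\ge\cM_*+2C_1 .
\]
Suppose that along a sequence $\theta_j\to0$ there are data satisfying \eqref{data} with $t_*>C_*/\theta_j$. By \eqref{global} we may apply Proposition \ref{prop:limit} in the original frame, with $t_j=C_*/\theta_j$ and $L=\tau_1+1$. The limit $Z$ is of type I. By \eqref{mass}, its total mass is at least $\cM_*+2C_1$, and by continuity this holds on all of $[0,L]$.

The reflected function $Z(t,1-s)$ is a solution of type II. By \eqref{capII}, the mass of $Z$ in $(\frac34,1)$ is at most $2C_1$ for $t\ge1$. Hence $\cM(t,\frac34)\ge\cM_*$ on $[1,\tau_1+1]$. This contradicts Lemma \ref{lem:crit}. So there is $\theta_0(\e,A)$ such that $t_*\le C_*/\theta$ for all $\theta\le\theta_0$ and all data satisfying \eqref{data}.

\textit{Step 4: the density blows up.} Let $t_2<t_*$, $\bar z=\max\{U,\sup_{t\le t_2}z\}$ and $a=U/\bar z$. By \eqref{global},
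\[
z\le\min\{\bar z,U/h\}\le2UH_a,\qquad H_a\le2\bar z/U .
\]
We apply Lemma \ref{lem:major} with this $a$. It gives $\Qg(F,F)\lesssim\bar z^2m$, so $\|F(t)\|\lesssim A+t\bar z^2$ by Lemma \ref{lem:local}(a). It also gives $|G_1|\le C\theta U\bar z\le\bar z/2$, after decreasing $\theta_0$. Since $\cP$ has a density, \eqref{wall} yields
\[
\bar z\le2\esssup_{t\le t_2,\ y\in\Gamma}z+CA+U .
\]
As $\|F(t)\|\to\infty$ when $t\to t_*$, the essential supremum of $z$ over $(0,t_*)\times\Gamma$ is infinite.

Let $(t,y)$ be a Lebesgue point of $z$, and let $V=\{|v|\le1,\ n(y)\cdot v\le-\frac12\}$. Let $(t',x)$ be within distance $\delta/2$ of $(t,y-\delta n(y))$. For small $\delta$, the map $v\mapsto(t'-\tb,\xb)$ sends $V$ into a ball of radius $C\delta$ around $(t,y)$. It pushes $\mathrm dv$ forward to a measure with density at most $C\delta^{-3}$. Moreover $g=O(\delta)$ on $V$. Hence, uniformly in such $(t',x)$,
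\[
\int_VF(t',x,v)\dd v\ge\frac{z(t,y)}C-o(1)\qquad\text{as }\delta\to0,
\]
with an absolute constant $C$. This proves \eqref{blowup} and completes the proof of Theorem \ref{thm:main}. \qed

\appendix
\section{Remark on smooth domains}
Domains $\Omega^j$ as in Corollary \ref{cor} are obtained by rounding off the two tips of $\Omega$.

\begin{proof}[Proof of Corollary \ref{cor}]
Suppose that the conclusion fails. By Lemma \ref{lem:local}, along a subsequence $F^j$ exists on $[0,t_*)$ and satisfies $\|F^j(t)\|\le K$ there. Fix $t_2<t_*$. Let $\mathcal Y_j(t)$ be the integral of $|F^j-F|$ over $(\Omega\cap\{1/j<s<1-1/j\})\times\R^3$.

On the common wall, the incoming flux of $|F^j-F|$ equals $|z^j-z|$, which does not exceed its outgoing flux. The two cross-sections $s=1/j$ and $s=1-1/j$ contribute $O(j^{-2})$. Furthermore
\[
\int|Q(F^j,F^j)-Q(F,F)|\dd v\lesssim\int\jv|F^j-F|\dd v ,
\]
with constants depending on $K$ and $t_2$. We split the last integral at $|v|=N\ge1$. For $t\le t_2$ we get
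\[
\mathcal Y_j'\le CN\mathcal Y_j+C\big(j^{-2}+e^{-N^2/8}\big),\qquad\mathcal Y_j(0)=0 .
\]
Apply Gronwall's inequality, and let first $j\to\infty$ and then $N\to\infty$. This gives $\mathcal Y_j(t)\to0$. Therefore $F(t)\le Km$ almost everywhere, for every $t<t_*$. This contradicts \eqref{blowup}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ADTY} K.~Aoki, P.~Degond, S.~Takata and H.~Yoshida, \emph{Diffusion models for Knudsen compressors}, Phys. Fluids 19 (2007), 117103.

\bibitem{AL} M.~Avellaneda and F.-H.~Lin, \emph{Compactness methods in the theory of homogenization}, Comm. Pure Appl. Math. 40 (1987), 803--847.

\bibitem{Ba} H.~Babovsky, \emph{On Knudsen flows within thin tubes}, J. Stat. Phys. 44 (1986), 865--878.

\bibitem{BCG} J.~Bedrossian, J.~Chen, M.~P.~Gualdani, S.~Ji, V.~Vicol and J.~Yang, \emph{Finite time singularities in the Landau equation with very hard potentials}, arXiv:2602.05981.

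\bibitem{CHR} J.~A.~Carrillo, K.~Hopf and J.~L.~Rodrigo, \emph{On the singularity formation and relaxation to equilibrium in 1D Fokker--Planck model with superlinear drift}, Adv. Math. 360 (2020), 106883.

\bibitem{CK1} H.~Chen and C.~Kim, \emph{Regularity of stationary Boltzmann equation in convex domains}, Arch. Ration. Mech. Anal. 244 (2022), 1099--1222.

\bibitem{CK2} H.~Chen and C.~Kim, \emph{Gradient decay in the Boltzmann theory of non-isothermal boundary}, Arch. Ration. Mech. Anal. 248 (2024).

\bibitem{CGJSY} J.~Chen, M.~P.~Gualdani, S.~Ji, W.~Sun and J.~Yang, \emph{Finite-time singularities in the non-cutoff Boltzmann equation with very hard potentials}, arXiv:2612.22151.

\bibitem{CD} G.~Choquet and J.~Deny, \emph{Sur l'\'equation de convolution $\mu=\mu*\sigma$}, C. R. Acad. Sci. Paris 250 (1960), 799--801.

\bibitem{DV} L.~Desvillettes and C.~Villani, \emph{On the trend to global equilibrium for spatially inhomogeneous kinetic systems: the Boltzmann equation}, Invent. Math. 159 (2005), 245--316.

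\bibitem{Do} A.~A.~Donkov, S.~Tiwari, T.~Liang, S.~Hardt, A.~Klar and W.~Ye, \emph{Momentum and mass fluxes in a gas confined between periodically structured surfaces at different temperatures}, Phys. Rev. E 84 (2011), 016304.

\bibitem{DW} R.~Duan and Y.~Wang, \emph{The Boltzmann equation with large-amplitude initial data in bounded domains}, Adv. Math. 343 (2019), 36--109.

\bibitem{EJ} T.~M.~Elgindi and I.-J.~Jeong, \emph{Finite-time singularity formation for strong solutions to the axi-symmetric 3D Euler equations}, Ann. PDE 5 (2019).

\bibitem{EGKM} R.~Esposito, Y.~Guo, C.~Kim and R.~Marra, \emph{Non-isothermal boundary in the Boltzmann theory and Fourier law}, Comm. Math. Phys. 323 (2013), 177--239.

\bibitem{GHS} W.~Golding, C.~Henderson and L.~Silvestre, \emph{Pointwise bounds and obstructions to blowup for the Landau and Boltzmann equations}, arXiv:2605.20426.

\bibitem{Guo} Y.~Guo, \emph{Decay and continuity of the Boltzmann equation in bounded domains}, Arch. Ration. Mech. Anal. 197 (2010), 713--809.

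\bibitem{GKTT} Y.~Guo, C.~Kim, D.~Tonon and A.~Trescases, \emph{Regularity of the Boltzmann equation in convex domains}, Invent. Math. 207 (2017), 115--290.

\bibitem{JSWZZ} N.~Jiang, F.~Shao, D.~Wei, Z.~Zhang and K.~Zhou, \emph{On blow-up for the cut-off Boltzmann equation with very hard potentials}, arXiv:2611.02970.

\bibitem{Kr} S.~N.~Kruzhkov, \emph{Quasilinear parabolic equations and systems with two independent variables}, Trudy Sem. Petrovsk. 5 (1979), 217--272.

\bibitem{LSU} O.~A.~Ladyzhenskaya, V.~A.~Solonnikov and N.~N.~Ural'tseva, \emph{Linear and quasilinear equations of parabolic type}, Amer. Math. Soc., 1968.

\bibitem{LLP} C.~D.~Levermore, H.~Liu and R.~L.~Pego, \emph{Global dynamics of Bose--Einstein condensation for a model of the Kompaneets equation}, SIAM J. Math. Anal. 48 (2016), 2454--2494.

\bibitem{OA} OpenAI, \emph{Nonuniqueness with local conservation for the hard-sphere Boltzmann equation}, preprint, 2026, github.com/openai/math.

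\bibitem{Si} L.~Simon, \emph{Schauder estimates by scaling}, Calc. Var. Partial Differential Equations 5 (1997), 391--407.

\bibitem{So} Y.~Sone, \emph{Molecular gas dynamics: theory, techniques, and applications}, Birkh\"auser, 2007.

\bibitem{To} G.~Toscani, \emph{Finite time blow up in Kaniadakis--Quarati model of Bose--Einstein particles}, Comm. Partial Differential Equations 37 (2012), 77--87.

\end{thebibliography}

\end{document}
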